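\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cE}{\mathcal E}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\qedbox}{\hfill$\Box$}
\begin{document}

\begin{center}
{\Large\bf The $FP_n$- and $\Sigma^n$-Conjectures hold rationally\\
for soluble groups of finite rank}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

In \S10.7 of [BG], Bieri and Geoghegan discuss two formulae for a finitely generated metabelian group $G$. The first, the $FP_n$-Conjecture, reads off the finiteness properties of $G$ from the geometric invariant $\Sigma^1(G)$. The second, the $\Sigma^n$-Conjecture, does the same for the higher invariants $\Sigma^n(G)$. For metabelian groups of finite Pr\"ufer rank these are theorems of \AA berg [\AA\,86] and Meinert [Me 96].

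For soluble groups of larger derived length both formulae are false. Abels [Ab 87] showed that even the finite presentability of a soluble $S$-arithmetic group depends on a second condition, which is invisible in $\Sigma^1(G)$.

We prove that, for groups of finite rank, this failure is caused entirely by torsion at finitely many primes. Once those primes are inverted in the coefficient ring, both formulae hold in every dimension and for every derived length. In particular, let $G$ be a finitely generated nilpotent-by-abelian linear group over a number field.

\begin{itemize}
\item $G$ is of type $FP_n$ over $\QQ$ if and only if $\Sigma^1(G)^c$ is $n$-tame. See Theorem A.
\item In that case $\Sigma^n(G;\QQ)$ is given by the formula of the $\Sigma^n$-Conjecture. See Theorem B.
\item The same method determines the rational finiteness properties of every $S$-arithmetic group over a number field, soluble or not. See Theorem C.
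\end{itemize}

The answers can be very different from the integral ones. For instance, $\ZZ[1/p]^{2n}\rtimes\Sp_{2n}(\ZZ[1/p])$ turns out to be of type $FP_n$ over $\QQ$, although it is not finitely presented.

We let $G$ act on a complex glued together from Euclidean flats, which are indexed by a $p$-adic nilpotent group $U$. We do not compute the homology of this complex. Instead we show that every non-zero $U$-submodule of its $j$-th homology contains a non-zero class which is fixed by all the weight subgroups of $U$ with weights outside some $j$-dimensional subspace. When $p$ is invertible such a class survives division by these subgroups, and tameness makes the quotient contractible. A fuller outline, and an account of earlier work, are given in \S1.

\section{Outline, Main Results and Examples}

1.1 {\bf The invariants.} Throughout, $k$ is a non-zero commutative ring and $n\ge1$. For a finitely generated group $G$ let $S(G)$ be the sphere of classes $[\chi]$ of non-zero characters $\chi:G\to\RR$ modulo positive scalars. Put $G_\chi=\{g\mid\chi(g)\ge0\}$. Following [BR 88], define
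\[
\Sigma^n(G;k)=\{[\chi]\in S(G)\mid k\mbox{ is of type $FP_n$ as a left $kG_\chi$-module}\}.
\]
For $n=1$ this set does not depend on $k$, and is written $\Sigma^1(G)$. A superscript $c$ denotes the complement in $S(G)$.

Let $\Delta$ be a set of rays, or of vectors, in a real vector space. We call $\Delta$ {\em $n$-tame} if $0$ is not a non-empty positive linear combination of at most $n$ members of $\Delta$. We write $\conv_n\Delta$ for the set of rays spanned by the non-zero combinations of this kind.

1.2 {\bf Soluble groups of finite rank.} We consider groups $G$ with the following property.
\begin{itemize}
\item[$(*)$] $G$ is finitely generated, and $G'$ is nilpotent with finite torsion subgroup and finite Hirsch length.
\end{itemize}
The metabelian groups satisfying $(*)$ are the MFPR groups of [BG]. Every finitely generated soluble linear group over a number field has a subgroup of finite index satisfying $(*)$. So does every finitely generated, virtually torsion-free, soluble group of finite Pr\"ufer rank.

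The group $G$ acts on the finite-dimensional space $G'/G''\otimes\QQ$. Let $\pi(G)$ be the set of primes $p$ such that some eigenvalue in $\overline{\QQ}_p$ of some element of $G$ is not a $p$-adic unit. This set is finite.

{\bf Theorem A.} {\em Let $G$ satisfy $(*)$ and let the primes in $\pi(G)$ be invertible in $k$. Then $G$ is of type $FP_n$ over $k$ if and only if $\Sigma^1(G)^c$ is $n$-tame.}

{\bf Theorem B.} {\em If, in the situation of Theorem A, $G$ is of type $FP_n$ over $k$, then}
\[
\Sigma^n(G;k)^c=\conv_n\Sigma^1(G)^c .
\]

The set $\Sigma^1(G)^c$ is finite and explicit. It consists of the classes of the non-zero characters $-\log|\lambda|_p$, where $\lambda$ runs through the eigencharacters of $G$ on $G'/G''\otimes\overline{\QQ}_p$. This description is classical, and is recovered in \S6.3. It shows that $\Sigma^1(G)=\Sigma^1(G/G'')$. Comparing Theorem A with \AA berg's theorem, we obtain:

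{\bf Corollary.} {\em A group $G$ satisfying $(*)$ is of type $FP_n$ over $\QQ$ if and only if $G/G''$ is of type $FP_n$ over $\ZZ$.}

1.3 {\bf $S$-arithmetic groups.} Let ${\bf G}$ be any connected linear algebraic group over a number field $K$. Let $S$ be a finite set of places containing the infinite ones. For each finite $v\in S$ choose a maximal $K_v$-split torus ${\bf T}_v$ of ${\bf G}$, and let ${\bf U}_v$ be the unipotent radical of a minimal parabolic $K_v$-subgroup containing ${\bf T}_v$. Let $\Omega_v$ be the set of weights of ${\bf T}_v$ on the abelianization of the Lie algebra of ${\bf U}_v$, including $0$ if it occurs.

{\bf Theorem C.} {\em Let $\Gamma$ be an $S$-arithmetic subgroup of ${\bf G}$, and let the residue characteristics of the finite places in $S$ be invertible in $k$. Then $\Gamma$ is of type $FP_n$ over $k$ if and only if $\Omega_v$ is $n$-tame for every finite $v\in S$.}

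1.4 {\bf Earlier work.} Tameness was introduced by Bieri and Strebel [BS 80] for $n=2$, and its higher version is studied by Bieri and Groves [BGr 82]. For metabelian $G$ and $k=\ZZ$, the statements of Theorems A and B are those of [\AA\,86] and [Me 96].

Beyond the metabelian case, Abels [Ab 87] proved that $\Gamma$ is finitely presented if and only if, for each finite $v\in S$, the set $\Omega_v$ is $2$-tame and $0$ is not a weight on the second homology of the Lie algebra of ${\bf U}_v$. Tiemeyer [Ti 97] reduced the higher integral finiteness properties of $\Gamma$ to compactness properties of the groups ${\bf G}(K_v)$. For $n\ge3$ the published computations known to us concern particular families. These include reductive groups [BoSe 76], Abels' groups and their relatives [AB 87, Wi 13], and the invariants $\Sigma^n$ of Borel subgroups of classical groups at large primes [Sch 23].

Two ideas in our proof have clear precursors. Building a complex one flat at a time, as in \S2, is \AA berg's method. Theorem 3.1 is a homological relative, in all dimensions, of Abels' argument that the amalgam of the contracting subgroups of $U$ is a central extension of $U$; see also [CT 17].

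1.5 {\bf Examples.}

A) {\bf Affine symplectic groups.} Let $\Gamma=\ZZ[1/p]^{2n}\rtimes\Sp_{2n}(\ZZ[1/p])$. Here $\Omega_p$ consists of the simple roots together with the lowest weight of the standard module:
\[
\varepsilon_1-\varepsilon_2,\ \ldots,\ \varepsilon_{n-1}-\varepsilon_n,\ \ 2\varepsilon_n,\ \ -\varepsilon_1 .
\]
Any $n$ of these are linearly independent, and all $n+1$ satisfy a positive relation. By Theorem C, $\Gamma$ is of type $FP_n$ over $\ZZ[1/p]$, and it is not of type $FP_{n+1}$ over $\QQ$.

On the other hand, the symplectic form is a $2$-cocycle defining a central extension of $\Gamma$ by $\ZZ[1/p]$. In this extension the elements of $2\ZZ[1/p]$ are commutators. So the image of $H_2(\Gamma;\ZZ)\to\ZZ[1/p]$ contains $2\ZZ[1/p]$, and $\Gamma$ is not of type $FP_2$ over $\ZZ$.

The same statements hold for the soluble group obtained by replacing $\Sp_{2n}$ with its Borel subgroup. Thus the hypothesis on $k$ cannot be omitted. The dependence of finiteness properties on coefficients, familiar from [BeBr 97], occurs among arithmetic groups with gaps of arbitrary size.

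B) {\bf Borel subgroups.} Let $G={\bf B}(\ZZ[1/m])$, where $m>1$ and ${\bf B}$ is a Borel subgroup of a Chevalley group. The characters $-\log|a|_p$, for $a$ a simple root and $p\mid m$, are linearly independent. They span a spherical simplex in $S(G)$. By Theorem B, $\Sigma^n(G;\ZZ[1/m])^c$ is the $(n-1)$-skeleton of this simplex. There is no restriction on the root system or on the primes.

1.6 {\bf Outline.} In \S2 we construct the complex $X$ and cut it into convex pieces. The fixed class theorem is proved in \S3. In \S4 we deduce that tameness makes the components of $X$, and suitable half-spaces in them, highly acyclic. The converse is in \S5. Discrete groups enter only in \S6.

\section{A Complex of Flats}

2.1 {\bf Weighted groups.} Let $\pi$ be a finite set of primes, all invertible in $k$. Homology has coefficients in $k$. Let $\uu$ be a finite direct product of finite-dimensional nilpotent Lie algebras, each over a finite extension of some $\QQ_p$ with $p\in\pi$. Let $U$ be $\uu$ with the Campbell--Hausdorff multiplication. In \S\S2--5 we assume that the following data are given.
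\begin{enumerate}
\item[(i)] A Lie algebra grading of each factor of $\uu$ by linear forms on $\RR^s$, called {\em weights}.
\item[(ii)] Homogeneous bases of the factors, adapted to their lower central series. We list these together as $e_1,\dots,e_d$, in order of increasing lower central degree. We write $\delta_i$ for the weight of $e_i$ and $K_i$ for its field.
\item[(iii)] Constants $c_i>0$ such that, for every $x\in\RR^s$, the box
\[
F_x=\Big\{\sum u_ie_i\ \Big|\ |u_i|\le c_i\exp\delta_i(x)\mbox{ for all }i\Big\}
\]
is a subgroup of $U$.
\end{enumerate}
The subgroups $K_ie_i$ are the {\em axes} of $U$. Let $\Omega$ be the set of {\em non-zero} weights of $\uu/[\uu,\uu]$.

Suppose the first non-zero coordinate of $f\in U$ is $f_i$. Then right multiplication by $f$ leaves the first $i-1$ coordinates unchanged and adds $f_i$ to the $i$-th. We refer to this as {\em triangularity}. It implies that $F_x$ is generated by its intersections with the axes.

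For $u\in U$ put $\supp u=\{\delta_i\mid u_i\ne0\}$. If $C$ is a convex cone of linear forms, then
\[
U_C=\{u\mid\supp u\subseteq C\}
\]
is a subalgebra, and hence a subgroup. If $E$ is a linear subspace, let $U^E$ be the subgroup generated by the axes whose weights are {\em not} in $E$. As a set it is the subalgebra generated by these axes. This subalgebra is an ideal, since $\delta\notin E$ and $\varepsilon\in E$ imply $\delta+\varepsilon\notin E$. So $U^E$ is closed and normal in $U$.

2.2 {\bf The complex.} Give $U$ the discrete topology and define
\[
X=(U\times\RR^s)/\!\sim,\qquad (u,x)\sim(uf,x)\ \mbox{ for }f\in F_x .
\]
The function $x\mapsto F_x$ jumps along a locally finite family of hyperplanes. Enlarge this family so that it cuts $\RR^s$ into bounded convex cells. Then $F_x$ is constant on open cells and can only increase on passing to a face. So $X$ is a CW-complex over $\RR^s$. It is the union of the {\em flats} $\{u\}\times\RR^s$.

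The group $U$ acts on the left. Cell stabilizers are compact open subgroups, and they fix their cells pointwise. Let $U^\circ$ be the subgroup generated by all the $F_x$. Then $\pi_0X=U/U^\circ$. Let $X^\circ$ be the component containing the flat of $1$.

Now fix a linear form $\chi$ on $\RR^s$. If $\chi\ne0$, fix $t\in\RR$, put $\Pi=\{x\mid\chi(x)\ge t\}$, and subdivide along $\partial\Pi$. If $\chi=0$, put $\Pi=\RR^s$. Let $Y$ be the part of $X$ lying over $\Pi$. For a convex cone $C$ let $Y_C\subseteq Y$ be the image of $U_C\times\Pi$.

2.3 {\bf Pieces.} In each $K_i$ choose a uniformizer $\varpi$ and a set of digits containing $0$. If $a\ne0$ has a finite $\varpi$-adic expansion, put $b(a)=|\varpi|^l$, where $l$ is the largest exponent with a non-zero digit. Put $b(0)=\infty$. Every coset of the ball $\{|a|\le r\}$ contains exactly one finite expansion $a$ with $b(a)>r$.

Call $u\in U$ {\em reduced} if all its coordinates have finite expansions. For reduced $u$ define an open convex polyhedron, possibly empty, by
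\[
P_u=\{x\in\RR^s\mid c_i\exp\delta_i(x)<b(u_i)\mbox{ whenever }u_i\ne0\}.
\]
The {\em piece} of $u$ is the image of $\{u\}\times(P_u\cap\Pi)$ in $Y$. It is a union of open cells. Put
\[
H_j(u)=H_j(\Pi,\Pi-P_u).
\]

{\bf Lemma 2.1.} (a) {\em $Y$ is the disjoint union of the pieces, and $Y_C$ is the union of the pieces of the reduced $u\in U_C$.}

(b) {\em Let $Y_1\subseteq Y_2$ be subcomplexes of $Y$ which are unions of pieces. If $H_j(u)=0$ for every piece in $Y_2-Y_1$, then $H_j(Y_2,Y_1)=0$.}

{\em Proof.} (a) Fix $x$ and $v\in U$. By triangularity we can adjust the coordinates of $v$ in turn, multiplying on the right by elements of $F_x\cap K_ie_i$, until we reach a reduced $u\in vF_x$ with $x\in P_u$. Only non-zero coordinates need adjusting, so $v\in U_C$ implies $u\in U_C$. Suppose $u'=uf$ were a second such element, and let $f_i$ be the first non-zero coordinate of $f\in F_x$. Then $u_i$ and $u'_i=u_i+f_i$ would be two distinguished representatives of the same coset, which is impossible.

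(b) Assign to a reduced $u$ the vector in $\NN^d$ which counts the non-zero digits in each coordinate. Well-order $\NN^d$ lexicographically. Let $x\in\partial P_u$, and let $u'$ be the reduced representative of $uF_x$ found in (a). Then $u'$ agrees with $u$ before the first index $i$ at which the inequality defining $P_u$ fails, and $u'_i$ is a proper truncation of $u_i$. So each piece is attached along pieces with smaller vectors.

This gives a well-ordered filtration of the cellular chain complex of $(Y_2,Y_1)$. Its successive quotients are direct sums of chain complexes of pairs $(\Pi,\Pi-P_u)$. Now use transfinite induction. \qedbox

2.4 {\bf The homology of a piece.}

{\bf Lemma 2.2.} {\em Let $u$ be reduced.}

(a) {\em If the span of $\chi$ and $\supp u$ has dimension greater than $j+\dim\RR\chi$, then $H_j(u)=0$.}

(b) {\em Suppose there is $\xi\in\ker\chi$ on which every element of $\supp u$ is non-negative, and at least one is positive. Then $H_*(u)=0$.}

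{\em Proof.} First let $P$ be any polyhedron in a real affine space $A$ given by finitely many inequalities $\beta_i<b_i$, with $\beta_i$ linear. Suppose some vector $\xi$ has $\beta_i(\xi)\ge0$ for all $i$, with at least one strict inequality. Translation along $\xi$ preserves $A-P$ and moves each compact set into $A-P$. Hence $H_*(A,A-P)=0$. If there is no such $\xi$, then $P$ is empty or is the product of $\bigcap\ker\beta_i$ with a bounded open convex set. So in all cases $H_*(A,A-P)$ is concentrated in degree $\dim\langle\beta_i\rangle$.

This proves the lemma when $\chi=0$. When $\chi\ne0$, separate the cells in $\partial\Pi$ from the others to obtain an exact sequence
\[
H_j(\partial\Pi,\partial\Pi-P_u)\to H_j(u)\to H_j\big(\RR^s,\RR^s-(P_u\cap\operatorname{int}\Pi)\big).
\]
Apply the first paragraph to the two outer terms. If $r$ is the dimension of the span in (a), they are concentrated in degrees $r-1$ and $r$. Under the hypothesis of (b) both vanish. \qedbox

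2.5 {\bf Averaging.} The hypothesis on $k$ enters \S\S3--5 only through the next lemma.

{\bf Lemma 2.3.} {\em Let $M$ be a closed subgroup of $U$ and let $Z$ be an $M$-invariant subcomplex of $Y$. Then $H_j(Z)\to H_j(M\backslash Z)$ is surjective, and it is injective on the classes fixed by $M$. The same holds for reduced homology.}

{\em Proof.} The group $M$ is a directed union of compact pro-$\pi$ subgroups $B$, and $H_j(M\backslash Z)=\varinjlim H_j(B\backslash Z)$. Each $B$-orbit of cells is finite, of cardinality invertible in $k$. So averaging over $B$ identifies $H_j(B\backslash Z)$ with the direct summand $H_j(Z)^B$ of $H_j(Z)$. \qedbox

\section{Fixed Classes in Homology}

3.1 {\bf The main technical result.}

{\bf Theorem 3.1.} {\em Let ${\cal M}$ be a non-zero $kU$-submodule of $H_j(Y)$. Then there is a subspace $D$ of linear forms, with $\chi\in D$ and $\dim D\le j+\dim\RR\chi$, such that $U^D$ fixes a non-zero element of ${\cal M}$.}

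Put $e=j+\dim\RR\chi$. Call a subspace {\em special} if it is spanned by $\chi$ and some of the $\delta_i$. For special $D$, let $\cE(D)$ be the finite set of special subspaces $E\supseteq D$ with $\dim E\le e$. Put
\[
Y(D)=\bigcup_{E\in\cE(D)}Y_E .
\]
This is empty when $\dim D>e$. It is invariant under $U_D$.

3.2 {\bf The effect of one axis.}

{\bf Proposition 3.2.} {\em Let $D$ be special, let $u$ lie on an axis of weight $\delta\notin D$, and put $D'=D+\RR\delta$. If $c\in H_j(Y)$ comes from $H_j(Y(D))$, then $uc-c$ comes from $H_j(Y(D'))$.}

{\em Proof.} The element $u$ acts on the pair $(Y,Y(D'))$. By the exact sequence of this pair, it is enough to show that $u$ fixes pointwise the image of
\[
H_j(Y(D),Y(D'))\to H_j(Y,Y(D')).
\]

Let $E\in\cE(D)$. If $\dim E<e$, or if $\delta\in E$, then $E+\RR\delta\in\cE(D')$, and so $Y_E\subseteq Y(D')$. There remain the $E$ with $\dim E=e$ and $\delta\notin E$. For such an $E$ put
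\[
Y_E^-=\bigcup\{Y_{E'}\mid E'\in\cE(D),\ E'\subsetneq E\}\ \subseteq\ Y(D').
\]
Let $E''\ne E$ be another member of $\cE(D)$. By Lemma 2.1(a), $Y_E\cap Y_{E''}=Y_{E'}$, where $E'$ is spanned by $\chi$ and the weights in $E\cap E''$. This $E'$ is special and satisfies $D\subseteq E'\subsetneq E$, so the intersection lies in $Y_E^-$. Hence
\[
H_j(Y(D),Y(D'))=\bigoplus_E H_j(Y_E,Y_E^-),
\]
and we may deal with one $E$ at a time.

For a subspace $E'\subseteq E$ write $Z_{E'}=Y_{E'+\RR_{\ge0}\delta}$. Put
\[
Z_E^-=\bigcup\{Z_{E'}\mid E'\in\cE(D),\ E'\subsetneq E\}.
\]
We have inclusions of pairs
\[
(Y_E,Y_E^-)\subseteq(Z_E,Z_E^-)\subseteq(Y,Y(D')),
\]
and $u$ preserves the middle pair.

The first inclusion is a homology equivalence. To see this, choose $\xi\in\RR^s$ annihilated by $E$ and with $\delta(\xi)=1$. Note that $\chi(\xi)=0$. Let $v$ be reduced, with its piece in $Z_E-Y_E$ or in $Z_E^--Y_E^-$. Then $\supp v$ lies in $E+\RR_{\ge0}\delta$ but not in $E$. In the second case this uses $(E'+\RR_{\ge0}\delta)\cap E=E'$. So $H_*(v)=0$ by Lemma 2.2(b). By Lemma 2.1(b), both $Y_E\subseteq Z_E$ and $Y_E^-\subseteq Z_E^-$ are homology equivalences.

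Deleting the coordinates whose weights are not in $E$ is a homomorphism $U_{E+\RR_{\ge0}\delta}\to U_E$. It sends elements of $F_x$ into $F_x$, and it kills $u$. It therefore induces a retraction
\[
r:(Z_E,Z_E^-)\to(Y_E,Y_E^-)\qquad\mbox{with}\qquad r\circ u=r .
\]
Being left inverse to a homology equivalence, $r$ is a homology equivalence. So $u$ acts trivially on $H_j(Z_E,Z_E^-)$, and hence on the image of $H_j(Y_E,Y_E^-)$ in $H_j(Y,Y(D'))$. \qedbox

3.3 {\bf Proof of Theorem 3.1.} Every piece outside $Y(\RR\chi)$ satisfies the hypothesis of Lemma 2.2(a). By Lemma 2.1(b), $H_j(Y(\RR\chi))\to H_j(Y)$ is onto. We can therefore choose a special $D$ which is maximal subject to the condition that some non-zero $c\in{\cal M}$ comes from $H_j(Y(D))$. Then $\dim D\le e$.

Let $u$ lie on an axis of weight $\delta\notin D$. The class $uc-c$ belongs to ${\cal M}$, and by Proposition 3.2 it comes from $H_j(Y(D+\RR\delta))$. By maximality of $D$ it is zero. So $U^D$ fixes $c$. \qedbox

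\section{From Tameness to Acyclicity}

Write $X^\circ_{\chi\ge t}$ for the part of $X^\circ$ lying over $\{\chi\ge t\}$.

4.1 {\bf A contracting direction.}

{\bf Lemma 4.1.} {\em Let $\Omega$ be $n$-tame. Assume that $\chi=0$, or that the ray of $-\chi$ is not in $\conv_n\Omega$. Let $D$ be a subspace containing $\chi$ with $\dim D\le n-1+\dim\RR\chi$. Then there is $\xi\in\RR^s$ with $\chi(\xi)\ge0$ and $\alpha(\xi)>0$ for all $\alpha\in\Omega\cap D$.}

{\em Proof.} Let $\Theta$ be $\Omega\cap D$, together with $\chi$ if $\chi\ne0$. It suffices to show that $0$ is not in the convex hull of $\Theta$. Otherwise take a minimal positive relation among elements of $\Theta$. It has at most $\dim D+1$ terms.

If $\chi=0$, this contradicts $n$-tameness. So let $\chi\ne0$. If the relation involves $\chi$, it puts the ray of $-\chi$ in $\conv_n\Omega$. If it does not, then by tameness it has exactly $n+1$ terms, and by minimality these positively span $D$. Then $-\chi$ is a positive combination of at most $n$ of them. Either way we have a contradiction. \qedbox

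4.2 {\bf Acyclicity.}

{\bf Theorem 4.2.} {\em Let $\Omega$ be $n$-tame. Then $X^\circ$ is $(n-1)$-acyclic over $k$. If $\chi\ne0$ and the ray of $-\chi$ is not in $\conv_n\Omega$, then $X^\circ_{\chi\ge t}$ is $(n-1)$-acyclic over $k$ for every $t$.}

{\em Proof.} We prove both statements at once, taking $\chi=0$ for the first. Let $0\le j<n$, and let ${\cal M}$ be the kernel of $H_j(Y)\to H_j(\pi_0X)$, where $\pi_0X$ is regarded as a discrete space. We must show that ${\cal M}=0$.

Suppose not. Theorem 3.1 provides a subspace $D$ and a non-zero $c\in{\cal M}$ fixed by $U^D$. Let $\xi$ be given by Lemma 4.1. We use bars for images in $U/U^D$.

The Lie algebra of $U/U^D$ is generated by homogeneous elements whose weights are $0$ or lie in $\Omega\cap D$. So each of its non-zero weights is positive on $\xi$. Since $F_x$ is generated by its intersections with the axes, it follows that
\[
\overline F_x\subseteq\overline F_{x+\tau\xi}\quad(\tau\ge0)
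\qquad\mbox{and}\qquad
\bigcup_{\tau\ge0}\overline F_{x+\tau\xi}=\overline{U^\circ}.
\]
Thus $[\bar u,x]\mapsto[\bar u,x+\tau\xi]$, $\tau\ge0$, is a well defined semiflow on $U^D\backslash Y$.

The group $U^D$ is normal and lies in $U^\circ$, so $U^D\backslash Y$ maps onto $\pi_0X=U/U^\circ$. A compact subset of one fibre of this map lies over a bounded part of $\Pi$ and in finitely many flats. For large $\tau$ the semiflow carries it into a single copy of $\Pi$. Hence the fibres are acyclic, and $H_j(U^D\backslash Y)\to H_j(\pi_0X)$ is an isomorphism.

Therefore $c$ maps to zero in $H_j(U^D\backslash Y)$. But $c$ is non-zero and fixed by $U^D$, so this contradicts Lemma 2.3. \qedbox

\section{From Acyclicity to Tameness}

5.1 {\bf Passing to the abelianization.} A {\em symmetry} of $X^\circ$ is a map
\[
[u,x]\mapsto[v\,\theta(u),x+a],
\]
where $v\in U^\circ$, $a\in\RR^s$, and $\theta$ is a graded automorphism of $\uu$ with $\theta(F_x)=F_{x+a}$ for all $x$.

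Let $\alpha_i$, $i\in I$, be distinct elements of $\Omega$. Let $W_i$ be the part of $\uu/[\uu,\uu]$ of weight $\alpha_i$, and put $W=\prod W_i$. The group $U^\circ$ maps onto $W$; call the kernel $M$. The image of $F_x$ in $W$ has the form $\prod B_i(\alpha_i(x))$, where $B_i(\tau)$ is an increasing family of compact open subgroups of $W_i$. These have union $W_i$ and intersection $0$.

For $\rho\ge0$ let $\overline X_\rho$ be the complex defined as in \S2.2 from $W$ and the subgroups $\prod B_i(\alpha_i(x)+\rho)$. Then $\overline X_0=M\backslash X^\circ$. Symmetries act on each $\overline X_\rho$, compatibly with the projections $\overline X_0\to\overline X_\rho$.

For $0\ne w\in W_i$ let $\ell(w)$ be the least $\tau$ with $w\in B_i(\tau)$. Choose a complement $A$ of $\bigcap\ker\alpha_i$ in $\RR^s$. Each $\overline X_\rho$ retracts onto its part over $A$. In what follows $\prod(w_i-1)$ is computed in the group ring of $W$, and is applied to chains in the flat of the identity.

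5.2 {\bf Cycles.} The cycles below are the standard ones from the metabelian theory.

{\bf Proposition 5.1.} {\em Suppose that $\alpha_0,\dots,\alpha_m\in\Omega$ satisfy a positive relation, and that no proper subset of them does. Then $H_m(X^\circ)$ is not finitely generated over any group of symmetries.}

{\em Proof.} By Lemma 2.3 it is enough to prove this for $H_m(\overline X_0)$. Let $J_\rho$ be the kernel of $H_m(\overline X_0)\to H_m(\overline X_\rho)$. These are submodules. They increase with $\rho$ and exhaust $H_m(\overline X_0)$, because any compact set maps into a single flat when $\rho$ is large. We show that every $J_\rho$ is proper.

Choose $w_i\in W_i$ with $\ell(w_i)>\rho$. Then
\[
\Delta=\{x\in A\mid\alpha_i(x)\le\ell(w_i)\mbox{ for all }i\}
\]
is an $m$-simplex. The chain $z=\prod_i(w_i-1)\cdot\Delta$ is a cycle in $\overline X_0$, since $w_i$ fixes the $i$-th facet. Over points of $A$ near $0$, the $2^{m+1}$ translates of $\Delta$ occurring in $z$ remain disjoint in $\overline X_\rho$. So $z$ has non-zero local degree at some point of the part of $\overline X_\rho$ over $A$. Hence its class is not in $J_\rho$. \qedbox

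{\bf Proposition 5.2.} {\em Suppose that $-\chi=\sum_{i=1}^m a_i\alpha_i$, with $a_i>0$ and $\alpha_1,\dots,\alpha_m\in\Omega$ linearly independent. Then for every $t\ge0$ the map
\[
\tilde H_{m-1}(X^\circ_{\chi\ge0})\to\tilde H_{m-1}(X^\circ_{\chi\ge-t})
\]
is non-zero.}

{\em Proof.} By Lemma 2.3 we may work in $\overline X_0$, and hence in its part over $A$. This part is a product of $m$ trees. Choose $w_i\in W_i$ with $\sum a_i\ell(w_i)>t$. Then
\[
\Delta=\{x\in A\mid\chi(x)\le0,\ \alpha_i(x)\le\ell(w_i)\mbox{ for all }i\}
\]
is an $m$-simplex whose apex has $\chi<-t$. The boundary of the chain $y=\prod_i(w_i-1)\cdot\Delta$ lies over $\{\chi=0\}$. Suppose it bounded a chain $y'$ over $\{\chi\ge-t\}$. Then $y-y'$ would be an $m$-cycle with non-zero local degree near the apex. This is impossible in a contractible space. \qedbox

\section{Proofs of Theorems A--C}

6.1 {\bf Brown's criterion.} We need the following version of [Br 87]. Part (b) is a homological counterpart of the Invariance Theorem of [BG].

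{\bf Lemma 6.1.} {\em Let $G$ act on a CW-complex $Z$ which is $(n-1)$-acyclic over $k$. Assume that there are finitely many orbits of cells, and that cell stabilizers are of type $FP_\infty$ and fix their cells pointwise.}

(a) {\em $G$ is of type $FP_n$ over $k$. It is of type $FP_{n+1}$ over $k$ if and only if $H_n(Z)$ is a finitely generated $kG$-module.}

(b) {\em Let $\chi$ be a non-zero character and $h:Z\to\RR$ a continuous map with $h(gz)=\chi(g)+h(z)$. Then $[\chi]\in\Sigma^n(G;k)$ if and only if, for every $t$, there is $t'\le t$ such that $\tilde H_j(h^{-1}[t,\infty))\to\tilde H_j(h^{-1}[t',\infty))$ is zero for all $j<n$.}

{\em Proof.} The cellular chain modules are of type $FP_\infty$, so (a) follows by dimension shifting.

For (b), put $\Lambda=kG_\chi$ and note that cell stabilizers lie in $\ker\chi$. By induction on dimension, choose representatives for the orbits of cells so that all their faces are $G_\chi$-translates of representatives. The $G_\chi$-translates of the representatives form a subcomplex $Z_0$. Choose $g$ with $\chi(g)>0$ and put $Z_l=g^{-l}Z_0$. The $Z_l$ exhaust $Z$ and are interleaved with the sets $h^{-1}[t,\infty)$.

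The chain modules of $Z_l$ are finite sums of modules $\Lambda\otimes_{kG_\sigma}k$. They are therefore of type $FP_\infty$ over $\Lambda$. Hence, for any direct product of copies of $\Lambda$ and any $j<n$,
\[
\operatorname{Tor}^\Lambda_j\Big(\prod\Lambda,k\Big)=\varinjlim_l\prod H_j(Z_l).
\]
By the Bieri--Eckmann criterion [Bi 81, \S1], $k$ is of type $FP_n$ over $\Lambda$ if and only if, for all such products, this group maps isomorphically to $\prod k$ when $j=0$ and vanishes when $0<j<n$. That is equivalent to the stated condition. \qedbox

6.2 {\bf The action of a soluble group.} Let $G$ satisfy $(*)$. Put $\pi=\pi(G)$, $N=G'$ and $\RR^s=G/G'\otimes\RR$. Characters of $G$ are linear forms on $\RR^s$.

{\bf Proposition 6.2.} {\em There are data as in} \S2.1 {\em for which $\Omega$ is the set of non-zero characters $\log|\lambda|_p$, where $\lambda$ is an eigencharacter of $G$ on $G'/G''\otimes\overline{\QQ}_p$. They can be chosen so that $G$ acts on $X^\circ$ by cellular symmetries covering its translation action on $\RR^s$, with finitely many orbits of cells and with polycyclic stabilizers.}

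{\em Proof.} We may factor out the finite torsion subgroup of $N$. Let $N^{\QQ}$ be the Mal'cev completion of $N$, with Lie algebra ${\mathfrak n}$. Let $G^{\QQ}=N^{\QQ}G$ be the group obtained from $G$ by enlarging $N$ to $N^{\QQ}$. A finitely generated nilpotent quotient by a Mal'cev complete normal subgroup of finite Hirsch length is the image of a finitely generated nilpotent subgroup [KM 20, Theorem B]. So $G^{\QQ}=N^{\QQ}H$ with $H$ finitely generated and nilpotent. Put
\[
\uu=\prod_{p\in\pi}{\mathfrak n}\otimes\QQ_p ,
\]
and map $N^{\QQ}$ diagonally to $U$.

{\em The grading.} As $H$ is nilpotent, ${\mathfrak n}\otimes\QQ_p$ is a direct sum of $H$-invariant subspaces $\uu_{p,\delta}$, where $\delta:H\to\RR$ is a homomorphism and all eigenvalues of $h\in H$ on $\uu_{p,\delta}$ have absolute value $\exp\delta(h)$. These subspaces are obtained by grouping the generalized eigenspaces of a subgroup of finite index with connected Zariski closure. They form a Lie algebra grading. The group $H\cap N^{\QQ}$ acts unipotently, so each $\delta$ is a linear form on $\RR^s$. The set $\Omega$ is as stated. The elements of $H\cap N^{\QQ}$ have weight $0$, because $H$ is nilpotent.

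{\em The boxes.} On $\uu_{p,\delta}$, the operator norm of $h$ is at most a constant times $\exp\delta(h)$. Indeed this holds on each cyclic subgroup, the field being non-archimedean, and $H$ is a product of finitely many cyclic subgroups. Taking a supremum over $H$, we get an ultrametric norm on $\uu_{p,\delta}$ with $\|hv\|=\exp\delta(h)\,\|v\|$.

Let $\gamma_l\uu$ be the lower central series. Given constants $1\le M_1\le M_2\le\cdots$, put
\[
F_x=\sum_l\{v\in\gamma_l\uu\mid\|v_{p,\delta}\|\le M_l\exp\delta(x)\mbox{ for all }p,\delta\}.
\]
An iterated bracket of two or more elements, taken from the summands $l_1,l_2,\dots$, lies in $\gamma_l\uu$ with $l=\sum l_i$. This $l$ exceeds every $l_i$. So if the $M_l$ increase fast enough, every $F_x$ is closed under the Campbell--Hausdorff product. Also $hF_xh^{-1}=F_{x+\bar h}$, where $\bar h$ is the image of $h\in H$ in $\RR^s$.

The set $F_x$ is the product of the balls of radius $\exp\delta(x)$ for certain new norms on the $\uu_{p,\delta}$, which do not depend on $x$. An ultrametric norm over a local field has an orthogonal basis adapted to any given flag [We 67, II \S1]. Such bases supply (ii) and (iii) of \S2.1.

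Write each member of a finite generating set of $G$ as $vh$ with $v\in N^{\QQ}$ and $h\in H$. We take $M_1$ so large that $F_0$ contains these elements $v$, as well as a finite generating set of $H\cap N^{\QQ}$. Having weight $0$, the group $H\cap N^{\QQ}$ then lies in every $F_x$.

{\em The action.} For $v\in N^{\QQ}$ and $h\in H$ define
\[
vh\cdot[u,x]=[v\,huh^{-1},x+\bar h].
\]
This is well defined because $H\cap N^{\QQ}\subseteq F_x$. The generators of $G$ preserve $X^\circ$. The family of hyperplanes along which $F_x$ jumps is invariant. Adding an integer grid to it, we obtain a $G$-invariant cell structure.

{\em Stabilizers.} The finitely generated $G/G'$-module $G'/G''$ has finite rank, and so has finite torsion. Its eigenvalues are integral away from $\pi$. So it is $\pi$-minimax: it has a finite series whose factors are cyclic, or quasicyclic for primes in $\pi$. The same then holds for the nilpotent group $N$.

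A cell stabilizer has trivial image in $\RR^s$. So it is a finite extension of a subgroup of $N$ which is bounded in $U$. Such a subgroup has a central series whose factors are subgroups of groups $\ZZ[1/\pi]^r$ bounded at every $p\in\pi$. These factors are finitely generated, so the stabilizer is polycyclic.

{\em Orbits.} Let $\widehat N$ be the closure of the image of $N$ in $U$. It is open, since it contains the closure of a finitely generated subgroup of full Hirsch length. It is normalized by $G$. So it contains every $u$ for which there is $g\in G$ with $g^iug^{-i}\to1$ as $i\to\infty$.

The subgroup generated by these elements $u$ is a subalgebra normalized by $G$. It is an ideal, as $N$ is Zariski dense, and so it is also $H$-invariant. On the quotient of $\uu$ by this ideal, every eigenvalue of every $g\in G$ has absolute value $1$. Since $vh$ and $h$ have the same eigenvalues, the ideal contains all the axes of non-zero weight. Thus $\widehat N\supseteq U^{\{0\}}$.

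Now $U^\circ=U^{\{0\}}F_0$ and $F_0$ is compact. So $\widehat N$ has finite index in $U^\circ$, and $N$ has finitely many orbits on each set $U^\circ/F_x$. As $G$ acts cocompactly on $\RR^s$, it has finitely many orbits of cells in $X^\circ$. \qedbox

6.3 {\bf Soluble groups.}

{\em Proof of Theorems A and B.} We use the action of Proposition 6.2. Suppose that $\Omega$ is $n$-tame. By Theorem 4.2 and Lemma 6.1(a), $G$ is of type $FP_n$ over $k$. Let $\chi\ne0$. If the ray of $-\chi$ is not in $\conv_n\Omega$, then $[\chi]\in\Sigma^n(G;k)$ by Theorem 4.2 and Lemma 6.1(b). If it is, then $-\chi$ is a positive combination of at most $n$ linearly independent elements of $\Omega$, and $[\chi]\notin\Sigma^n(G;k)$ by Proposition 5.2. Hence
\[
\Sigma^n(G;k)^c=\conv_n(-\Omega).
\]

The set $\Omega$ is always $1$-tame. So the case $n=1$ shows that $\Sigma^1(G)^c$ is the set of rays spanned by $-\Omega$. In particular $\Sigma^1(G)^c$ is $n$-tame exactly when $\Omega$ is.

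It remains to show that $G$ is not of type $FP_n$ over $k$ when $\Omega$ is not $n$-tame. Let $m$ be the largest integer for which $\Omega$ is $m$-tame, so that $1\le m<n$. Then $X^\circ$ is $(m-1)$-acyclic by Theorem 4.2, and $H_m(X^\circ)$ is not finitely generated over $kG$ by Proposition 5.1. By Lemma 6.1(a), $G$ is not of type $FP_{m+1}$ over $k$. \qedbox

6.4 {\bf $S$-arithmetic groups.} The first step of the next proof is a variant, with coefficients in $k$, of Tiemeyer's reduction [Ti 97]; compare [CC 20].

{\em Proof of Theorem C.} Products are taken over the finite places $v\in S$, and $\pi$ is the set of their residue characteristics. Put
\[
L=\prod{\bf G}(K_v),\qquad U=\prod{\bf U}_v(K_v),\qquad L_1=U\rtimes\ZZ^s,
\]
where $\ZZ^s\subseteq\prod{\bf T}_v(K_v)$ is obtained by evaluating cocharacters at uniformizers. The closed subgroup $L_1$ is cocompact in $L$ [BoTi 65, \S9].

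Call a $kL$-module {\em smooth} if its elements have open stabilizers. Call it {\em standard} if it is a finite sum of modules $k[L/B]$, with $B$ a compact open pro-$\pi$ subgroup. By averaging, standard modules are projective among smooth modules. Every finitely generated smooth module is a quotient of a standard one. Say that $L$ is of type $FP_n$ if $k$ has a partial resolution of length $n$ by standard modules. Make the same definitions for $L_1$.

A standard $kL$-module restricts to a standard $kL_1$-module, by cocompactness. It also restricts to a $k\Gamma$-module of type $FP_\infty$. This is because $\Gamma\backslash L/B$ is finite [Bo 63], and the stabilizers in $\Gamma$ are arithmetic groups, which are of type $FP_\infty$ [BoSe 73]. It follows that, for a smooth $kL$-module, finite generation over $L$, over $L_1$ and over $\Gamma$ are equivalent. Now build a resolution of $k$ by standard $kL$-modules one step at a time, and apply dimension shifting to the successive kernels. We find that $\Gamma$ is of type $FP_n$ over $k$ if and only if $L_1$ is of type $FP_n$.

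If some $\Omega_v$ contains $0$, then $L_1$ maps onto the additive group $K_v$. It is then not compactly generated, and so not of type $FP_1$. This agrees with the theorem, so assume that no $\Omega_v$ contains $0$.

Grade the Lie algebra of $U$ by the logarithms of the absolute values of the eigenvalues of $\ZZ^s$. Choose a basis of weight vectors adapted to the lower central series. The $i$-th coordinate of a product $uw$ is $u_i+w_i$ plus a polynomial of weight $\delta_i$ in the earlier coordinates. So (iii) of \S2.1 holds if the $c_i$ increase fast enough.

The axes of non-zero weight generate $U$, so $X=X^\circ$. The group $L_1$ acts on $X$ by cellular symmetries, and the cellular chain modules are standard. Up to a non-zero factor at each place, $\Omega$ is the union of the sets $\Omega_v$, and these lie in independent subspaces. So $\Omega$ is $n$-tame if and only if every $\Omega_v$ is.

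If $\Omega$ is $n$-tame, Theorem 4.2 shows that $L_1$ is of type $FP_n$. If not, let $m<n$ be maximal such that $\Omega$ is $m$-tame. By Theorem 4.2, the chain complex of the $m$-skeleton of $X$ is a partial resolution of $k$. By Proposition 5.1, its module of $m$-cycles is not finitely generated. By Schanuel's lemma, $L_1$ is not of type $FP_{m+1}$. \qedbox

\section*{References}
\small
\begin{description}
\item[\AA\,86] H. \AA berg, Bieri--Strebel valuations (of finite rank), {\em Proc. London Math. Soc.} (3) {\bf 52} (1986), 269--304.
\item[Ab 87] H. Abels, {\em Finite presentability of $S$-arithmetic groups. Compact presentability of solvable groups}, Lecture Notes in Math. 1261, Springer, 1987.
\item[AB 87] H. Abels and K.S. Brown, Finiteness properties of solvable $S$-arithmetic groups: an example, {\em J. Pure Appl. Algebra} {\bf 44} (1987), 77--83.
\item[BeBr 97] M. Bestvina and N. Brady, Morse theory and finiteness properties of groups, {\em Invent. Math.} {\bf 129} (1997), 445--470.
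\item[Bi 81] R. Bieri, {\em Homological dimension of discrete groups}, 2nd edition, Queen Mary College Mathematics Notes, London, 1981.
\item[BG] R. Bieri and R. Geoghegan, Connectivity properties of group actions on non-positively curved spaces II: The geometric invariants, arXiv preprint, 1998.
\item[BGr 82] R. Bieri and J.R.J. Groves, Metabelian groups of type $(FP)_\infty$ are virtually of type $(FP)$, {\em Proc. London Math. Soc.} (3) {\bf 45} (1982), 365--384.
\item[BR 88] R. Bieri and B. Renz, Valuations on free resolutions and higher geometric invariants of groups, {\em Comment. Math. Helv.} {\bf 63} (1988), 464--497.
\item[BS 80] R. Bieri and R. Strebel, Valuations and finitely presented metabelian groups, {\em Proc. London Math. Soc.} (3) {\bf 41} (1980), 439--464.
\item[Bo 63] A. Borel, Some finiteness properties of adele groups over number fields, {\em Publ. Math. IH\'ES} {\bf 16} (1963), 5--30.
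\item[BoSe 73] A. Borel and J.-P. Serre, Corners and arithmetic groups, {\em Comment. Math. Helv.} {\bf 48} (1973), 436--491.
\item[BoSe 76] A. Borel and J.-P. Serre, Cohomologie d'immeubles et de groupes $S$-arithm\'etiques, {\em Topology} {\bf 15} (1976), 211--232.
\item[BoTi 65] A. Borel and J. Tits, Groupes r\'eductifs, {\em Publ. Math. IH\'ES} {\bf 27} (1965), 55--150.
\item[Br 87] K.S. Brown, Finiteness properties of groups, {\em J. Pure Appl. Algebra} {\bf 44} (1987), 45--75.
\item[CC 20] I. Castellano and G. Corob Cook, Finiteness properties of totally disconnected locally compact groups, {\em J. Algebra} {\bf 543} (2020), 54--97.
\item[CT 17] Y. Cornulier and R. Tessera, Geometric presentations of Lie groups and their Dehn functions, {\em Publ. Math. IH\'ES} {\bf 125} (2017), 79--219.
\item[KM 20] P.H. Kropholler and C. Mart\'\i nez-P\'erez, Homological dimension of elementary amenable groups, {\em J. reine angew. Math.} {\bf 766} (2020), 45--60.
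\item[Me 96] H. Meinert, The homological invariants for metabelian groups of finite Pr\"ufer rank: a proof of the $\Sigma^m$-conjecture, {\em Proc. London Math. Soc.} (3) {\bf 72} (1996), 385--424.
\item[Sch 23] E. Schesler, The $\Sigma$-invariants of $S$-arithmetic subgroups of Borel groups, {\em Trans. Amer. Math. Soc.} {\bf 376} (2023).
\item[Ti 97] A. Tiemeyer, A local-global principle for finiteness properties of $S$-arithmetic groups over number fields, {\em Transform. Groups} {\bf 2} (1997), 215--223.
\item[We 67] A. Weil, {\em Basic number theory}, Springer, 1967.
\item[Wi 13] S. Witzel, Abels's groups revisited, {\em Algebr. Geom. Topol.} {\bf 13} (2013), 3447--3467.
\end{description}

\end{document}
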